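\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[a4paper,textwidth=15cm,textheight=25cm]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{thmbis}{Theorem}
\newtheorem{corbis}[thmbis]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\renewcommand{\phi}{\varphi}
\newcommand{\IET}{\mathrm{IET}}
\newcommand{\Rec}{\mathrm{Rec}}
\newcommand{\Alt}{\mathrm{Alt}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbN}{\mathbb{N}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\calb}{\mathcal{B}}
\newcommand{\cald}{\mathcal{D}}
\newcommand{\calo}{\mathcal{O}}
\newcommand{\Can}{\mathfrak{C}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\m}{^{-1}}

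\begin{document}

\title{Rigidity of groups of rectangle exchange transformations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the group $\Rec_d$ of rectangle exchange transformations does not have the Haagerup property when $d\geq 2$. In particular, it is not amenable. For exchanges with parameters in the ring of the golden ratio, the Haagerup property fails exactly when $d\geq 3$.

When dyadic rescalings of the rectangles are allowed, one gets the Brin--Thompson groups $dV$. We prove that they have Kazhdan's property (T) for all $d\geq 2$, and that all their isometric actions on $L^p$-spaces, $1<p<\infty$, have a fixed point.
\end{abstract}

\subsection*{From intervals to rectangles}

How large can a group of piecewise translations be, if each of its elements has finitely many pieces? For the group $\IET$ of interval exchange transformations, most known results are restrictions. Dahmani, Fujiwara and Guirardel showed that the orbits of a finitely generated subgroup grow polynomially, that Kazhdan subgroups are finite \cite{DFG1}, and that finitely generated torsion-free solvable subgroups are virtually abelian \cite{DFG2}. Subgroups of rational rank at most $2$ are amenable \cite{JM,JMMS}, and almost every pair of elements satisfies a relation \cite{Go}. In the other direction, \cite[Section 4]{DFG2} builds many subgroups from \emph{lamps}: one takes several copies of a circle and permutes them over an arc.

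In dimension $d$, the analogue of $\IET$ is the group $\Rec_d$ of bijections of $[0,1)^d$ that are translations on each rectangle of a finite partition. Cornulier and Lacourte studied it in \cite{CL}, and asked whether it is amenable. Its finitely generated subgroups still have orbits of polynomial growth. Moreover, a group of polygon exchanges with parameters in $\bbZ[\frac{1+\sqrt5}2]$ was recently proved to be amenable, and this gave an infinite finitely presented simple amenable group \cite{OAI}. Non-amenable topological full groups of minimal $\bbZ^2$-actions do exist \cite{EM}, but the action there is built by hand so as to carry a free group.

One can also allow each piece to be rescaled by powers of $2$ along the axes. With dyadic pieces, this gives Thompson's group $V$ for $d=1$, and Brin's groups $dV$ in general. They are simple \cite{Br1,Br2} and of type $F_\infty$ \cite{FMWZ}. Farley showed that $V$ has the Haagerup property \cite{Fa}. For $d\geq2$, Kato showed that $dV$ has Serre's property FA \cite{Kat}. To our knowledge, it was not known whether $dV$ has the Haagerup property, or property (T), or neither.

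We show that in both settings, lamps that depend on several coordinates make the group rigid.

\subsection*{Results}

A countable group has the \emph{Haagerup property} if it has a metrically proper isometric action on a Hilbert space, and an arbitrary group has it if its countable subgroups do. Amenable groups have this property \cite{BCV}.

\begin{thmbis}[see Theorem \ref{thm_rec}]\label{thm_1}
Let $d\geq 2$ and $2\leq p<2d$. Then $\Rec_d$ has a finitely generated subgroup with no proper isometric action on any $L^p$-space. In particular, $\Rec_d$ does not have the Haagerup property, and is not amenable.
\end{thmbis}

The subgroups are explicit. For a subring $\calo\subset\bbR$, let $\Rec_d(\calo)$ be the group of rectangle exchanges whose vertices and translation vectors lie in $\calo^d$.

\begin{thmbis}[see Theorem \ref{thm_rec}]\label{thm_2}
Let $\calo\subset \bbR$ be the ring of integers of a number field of degree $r+1$. If $r(d-1)\geq 2$, then $\Rec_d(\calo)$ has a finitely generated subgroup $G$ with the following property. For every isometric action of $G$ on a Hilbert space, there are a point $\eta$ and distinct elements $g_n\in G$ such that $g_n\eta\to\eta$.
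\end{thmbis}

The group $G$ is generated by $d$ copies of a single group of interval exchanges, and this group is amenable if $r\leq 2$. For instance, two amenable groups of interval exchanges with cubic parameters, one acting horizontally and one vertically, generate a group without the Haagerup property.

The condition on $r$ and $d$ cannot be relaxed to $r(d-1)\geq1$. Indeed, $\Rec_2(\bbZ[\frac{1+\sqrt5}2])$ is a subgroup of the polygon exchange group that is proved amenable in \cite[Section 4]{OAI}. Combining this with Theorem \ref{thm_2} gives a dichotomy.

\begin{corbis}
The group $\Rec_d(\bbZ[\frac{1+\sqrt5}2])$ is amenable if $d\leq 2$, and does not have the Haagerup property if $d\geq 3$.
\end{corbis}

As in dimension one, polynomial growth of orbits prevents $\Rec_d$ from containing an infinite Kazhdan group. Rescalings remove this obstruction, and the same mechanism then gives a much stronger conclusion.

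\begin{thmbis}[Theorem \ref{thm_dV}]\label{thm_4}
For all $d\geq 2$, the Brin--Thompson group $dV$ has Kazhdan's property (T). Moreover, for $1<p<\infty$, every isometric action of $dV$ on an $L^p$-space has a fixed point.
\end{thmbis}

Thus the groups $dV$, $d\geq2$, are infinite simple Kazhdan groups of type $F_\infty$.

We prove nothing about $\IET$ itself: our criterion fails in dimension one, for a reason given in Remark \ref{rem_dim1}. We also do not know whether $\Rec_d$ contains a non-abelian free group.

\subsection*{About proofs}

Each of our groups $G=\langle S\rangle$ contains $N$ commuting copies of itself, supported on small disjoint cells. Suppose that $G$ acts on a Hilbert space, and that $S$ moves a point $\xi$ by at most $1$. Choose one generator in each cell, independently, and suppose that the product always moves $\xi$ by at most $\Lambda$. A variance computation then gives a nearby point that one of the copies of $S$ moves by only $O(\Lambda/\sqrt N)$. If $\Lambda$ is much smaller than $\sqrt N$, this can be iterated, and it produces a Cauchy sequence.

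There are exponentially many such products, so most have word length at least a constant times $N$. To bound $\Lambda$ we therefore need something better than word length. We choose generators that are conjugate to lamps with values in $\Alt(5)$. A commutator of two lamps is lit on the intersection of their supports. Together with a spectral gap, this shows that an arbitrary pattern of lamps on a grid moves $\xi$ no more, up to a constant, than the patterns depending on a single coordinate. The latter are cheap.

In $dV$, a cell can be mapped onto a smaller one. The Cauchy estimate shows that it can be mapped onto arbitrarily small cells at bounded total cost. Hence the subgroup supported on a cell has bounded orbits, and $dV$ is boundedly generated by three such subgroups.

Several ideas come from earlier work. Alternating a gain from parallel moves with a loss from simulating them is the scheme of Dinur's gap amplification \cite{Di}. It is also close to the construction of expanders in iterated wreath products by Rozenman, Shalev and Wigderson \cite{RSW}. Uniform spectral gaps for large powers of a finite group, in the spirit of Lemma \ref{lem_pattern}, appear in Kassabov's work \cite{Kas}. The use of bounded generation to prove property (T) goes back to Shalom \cite{Sh}. The coordinates of $2V$ were used as the stacks of a machine in \cite{BB,CS}.

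\section{Generalities}

\subsection{Definitions}

We fix an exponent $2\leq p<\infty$. An \emph{action} of a group $G$ is an action by affine isometries on a real $L^p$-space $\calb$. The case $p=2$ covers all Hilbert spaces.

\begin{dfn}
For $\xi\in\calb$ and $g\in G$, the \emph{displacement} is $\ell_\xi(g)=\|g\xi-\xi\|$. For $S\subset G$, we put $\ell_\xi(S)=\sup_{s\in S}\ell_\xi(s)$.
\end{dfn}

We have $\ell_\xi(g\m)=\ell_\xi(g)$, $\ell_\xi(gh)\leq\ell_\xi(g)+\ell_\xi(h)$, and $|\ell_\xi(g)-\ell_\eta(g)|\leq 2\|\xi-\eta\|$. If $S$ generates $G$ and $|g|$ denotes the word length, then $\ell_\xi(g)\leq |g|\,\ell_\xi(S)$.

An action is \emph{proper} if $\{g \mid \ell_\xi(g)\leq R\}$ is finite for all $R$. Since $\calb$ is uniformly convex, an action with a bounded orbit fixes the circumcenter of this orbit. By the Delorme--Guichardet theorem, a countable group has property (T) if and only if all its actions on Hilbert spaces have a fixed point \cite[Theorem 2.12.4]{BHV}.

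\subsection{Vector-valued estimates}

For a function $f$ from a finite probability space to $\calb$, we write $\|f\|_p=(\bbE\|f\|^p)^{1/p}$. We use two classical facts.

The first is the Riesz--Thorin theorem. An operator between spaces of scalar functions on finite measure spaces that has norm at most $c_2$ on $L^2$ and at most $c_\infty$ on $L^\infty$ has norm at most $c_2^{2/p}c_\infty^{1-2/p}$ on $L^p$. By Fubini's theorem, the same bound holds for $\calb$-valued functions.

The second is Burkholder's inequality \cite{Bu}: scalar martingale differences $f_i$ satisfy $\|\sum f_i\|_p\leq C_p\|(\sum f_i^2)^{1/2}\|_p$. By Fubini's theorem and the triangle inequality in $L^{p/2}$, it follows that $\calb$-valued martingale differences $f_1,\dots,f_m$ with $\|f_i\|\leq\delta$ everywhere satisfy
\begin{equation}\label{eq_burk}
\|f_1+\dots+f_m\|_p\leq C_p\sqrt m\,\delta .
\end{equation}

\begin{lem}\label{lem_sqrt}
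Consider an action of a finite group $F=F_1\times\dots\times F_m$. If $\ell_\xi(F_i)\leq\delta$ for all $i$, then $\ell_\xi(F)\leq 2C_p\sqrt m\,\delta$.
\end{lem}

\begin{proof}
Let $g=g_1\cdots g_m$ be uniform in $F$, and let $\bar\xi=\bbE\, g\xi$, a point fixed by $F$. Put
$$f_i=\bbE[g\xi\mid g_1,\dots,g_i]-\bbE[g\xi\mid g_1,\dots,g_{i-1}].$$
Each value of $f_i$ is an average of vectors $hg_i\xi-hg_i'\xi$ with $g_i,g_i'\in F_i$ and $h\in F$. Hence $\|f_i\|\leq\delta$. The sum of the $f_i$ is $g\xi-\bar\xi$, whose norm is constantly equal to $\|\xi-\bar\xi\|$. By \eqref{eq_burk}, $\xi$ is within $C_p\sqrt m\,\delta$ of a fixed point.
\end{proof}

\section{Commuting copies and lamps}

\subsection{A criterion for rigidity}

If $g\in G$, we write $g^{(i)}\in G^N$ for the element with $g$ in coordinate $i$ and $1$ elsewhere.

\begin{lem}\label{lem_gain}
Let $S\subset G$ be a finite set containing $1$, and consider an action of $G^N$. Assume that $\ell_\xi(S^N)\leq\delta$, where $S^N$ is the cartesian power. Then there are an index $i$ and a point $\xi'$ such that
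$$\|\xi'-\xi\|\leq\delta\qquad\text{and}\qquad \ell_{\xi'}(s^{(i)})\leq 4\delta\,(\#S/N)^{1/p}\quad\text{for all } s\in S.$$
\end{lem}

\begin{proof}
Give $S^N$ the uniform measure, with coordinates $s_1,\dots,s_N$. For a function $f$ on $S^N$, put $D_if=\bbE[f\mid s_i]-\bbE f$. On scalar functions, the $D_i$ are orthogonal projections of $L^2$ with pairwise orthogonal ranges, and they have norm at most $2$ on $L^\infty$. Interpolating the operator $f\mapsto(D_if)_i$, we get
$$\sum_{i=1}^N\|D_if\|_p^p\leq 2^p\|f\|_p^p$$
for all $f:S^N\to\calb$.

Take $f(g)=g\xi-\xi$, so that $\|f\|_p\leq\delta$. For some $i$ we have $\|D_if\|_p\leq2\delta N^{-1/p}$. The function $D_if$ depends only on $s_i$, so each of its values has norm at most $2\delta(\#S/N)^{1/p}$.

Let $\xi'=\bbE[g\xi\mid s_i=1]$. It is an average of points within $\delta$ of $\xi$, so $\|\xi'-\xi\|\leq\delta$. As the action is affine and the factors commute, $\bbE[g\xi\mid s_i=s]=s^{(i)}\xi'$. Thus $s^{(i)}\xi'-\xi'$ is the difference of two values of $D_if$.
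\end{proof}

\begin{prop}\label{prop_crit}
Let $G$ be generated by a finite set $S$ containing $1$. Let $\phi_1,\dots,\phi_N$ be endomorphisms of $G$ whose images commute pairwise. Assume that $\Lambda>0$ satisfies
\begin{equation}\label{eq_batch}
\ell_\xi\big(\phi_1(s_1)\cdots\phi_N(s_N)\big)\leq\Lambda\,\ell_\xi(S)
\end{equation}
for every action of $G$, every point $\xi$, and all $s_1,\dots,s_N\in S$. Assume also that
$$\theta:=4\Lambda\,(\#S/N)^{1/p}<1.$$

Then for every action of $G$, there are a point $\eta$, a constant $C$ and indices $i_1,i_2,\dots$ such that
$$\ell_\eta\big(\phi_{i_1}\circ\dots\circ\phi_{i_n}(g)\big)\leq C\theta^n|g|\qquad\text{for all } g\in G \text{ and } n\geq0.$$
\end{prop}

\begin{proof}
Fix a point $\xi_0$, and put $\varepsilon=\ell_{\xi_0}(S)$ and $\psi_0=\mathrm{id}$. Assume that we have constructed $\psi_n=\phi_{i_1}\circ\dots\circ\phi_{i_n}$ and $\xi_n$ with $\ell_{\xi_n}(\psi_n(S))\leq\theta^n\varepsilon$.

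Precomposing the given action with $\psi_n$ gives a new action of $G$, to which \eqref{eq_batch} applies. Hence, in the action of $G^N$ through
$$(g_1,\dots,g_N)\mapsto\psi_n\big(\phi_1(g_1)\cdots\phi_N(g_N)\big),$$
the set $S^N$ moves $\xi_n$ by at most $\Lambda\theta^n\varepsilon$. Lemma \ref{lem_gain} provides $i_{n+1}$ and $\xi_{n+1}$ with
$$\|\xi_{n+1}-\xi_n\|\leq\Lambda\theta^n\varepsilon,\qquad \ell_{\xi_{n+1}}\big(\psi_n\circ\phi_{i_{n+1}}(S)\big)\leq\theta^{n+1}\varepsilon.$$

The points $\xi_n$ converge to a point $\eta$, with $\|\eta-\xi_n\|\leq\Lambda\theta^n\varepsilon/(1-\theta)$. So $\ell_\eta(\psi_n(S))\leq C\theta^n$ for $C=\varepsilon\,(1+2\Lambda/(1-\theta))$. The statement follows by subadditivity.
\end{proof}

\subsection{Lamps in several variables}

From now on, $A=\Alt(5)$. Every element of $A$ is a commutator, and is a product of two involutions.

Let $I=I_1\times\dots\times I_m$ be a product of finite sets. For $a\in A$ and $J\subset I$, the \emph{lamp} $a_J\in A^I$ is the function equal to $a$ on $J$ and to $1$ elsewhere. We say that it \emph{depends on one variable} if $J$ is the preimage of a subset of some $I_j$. The basic identity is
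\begin{equation}\label{eq_comm}
[b_J,c_{J'}]=[b,c]_{J\cap J'}.
\end{equation}
It shows that the lamps depending on one variable generate $A^I$. The point of the next lemma is that the constant does not depend on the sizes of the sets $I_j$.

\begin{lem}\label{lem_pattern}
There is a constant $C(m,p)$ with the following property. Consider an action of $A^I$ and a point $\xi$. If $\ell_\xi(a_J)\leq\delta$ for all lamps depending on one variable, then $\ell_\xi(a_J)\leq C(m,p)\,\delta$ for all $a\in A$ and all $J\subset I$.
\end{lem}

\begin{proof}
By \eqref{eq_comm} and induction on the number of variables,
$$\ell_\xi(a_{J_1\times\dots\times J_m})\leq4^m\delta\qquad\text{for all }a\in A\text{ and } J_j\subset I_j.$$

Up to doubling the constant, we may assume that $a$ is an involution. Then $F=\{a_J\mid J\subset I\}$ is a group isomorphic to $(\bbZ/2\bbZ)^I$. Let $\nu$ be the law of $a_{J_1\times\dots\times J_m}$, where the $J_j\subset I_j$ are independent uniform random subsets.

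A non-trivial character $\chi$ of $F$ has the form $a_J\mapsto(-1)^{\#(J\cap K)}$ with $K\neq\emptyset$. The parity of $\#\big((J_1\times\dots\times J_m)\cap K\big)$ is a non-zero multilinear form over $\bbZ/2\bbZ$ in the indicator vectors of the $J_j$. Once $J_2,\dots,J_m$ are chosen, it is a linear form in $J_1$. Choosing these sets one at a time, we see that this linear form is non-zero with probability at least $2^{1-m}$. The conditional expectation of $\chi$ is $0$ in this case, and $1$ otherwise. Therefore
$$0\leq\hat\nu(\chi)\leq1-2^{1-m}.$$

Let $M$ be the operator of convolution by $\nu$ on functions on $F$. The operator $M^j-\bbE$ has norm at most $(1-2^{1-m})^j$ on $L^2$, and at most $2$ on $L^\infty$. So there is $j=j(m,p)$ for which it has norm at most $\frac12$ on $L^p$.

Let $\bar\xi$ be the barycenter of $F\xi$, and put $f(h)=h\xi-\bar\xi$ for $h\in F$. Then $\bbE f=0$ and $\|f\|_p=\|\xi-\bar\xi\|$. Moreover, $\|f(hh')-f(h)\|=\ell_\xi(h')\leq4^m\delta$ for $h'$ in the support of $\nu$. Hence
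$$\|f\|_p\leq\|f-M^jf\|_p+\|M^jf\|_p\leq j4^m\delta+\tfrac12\|f\|_p.$$
Thus $\xi$ is within $2j4^m\delta$ of the point $\bar\xi$, which is fixed by $F$.
\end{proof}

\section{Rectangle exchanges}

In this section, $\calo\subset\bbR$ is the ring of integers of a number field of degree $r+1\geq2$. We prove the following.

\begin{thm}\label{thm_rec}
Assume that $2\leq p<\frac{2rd}{r+1}$. There is a finitely generated subgroup $G<\Rec_d(\calo)$ such that, for every action of $G$ on an $L^p$-space, there are a point $\eta$ and distinct elements $g_n\in G$ with $g_n\eta\to\eta$. In particular, no such action is proper.
\end{thm}

For $p=2$, the hypothesis reads $r(d-1)\geq2$, and we get Theorem \ref{thm_2}. Theorem \ref{thm_1} follows by taking the field $\bbQ(2^{1/(r+1)})$ with $r$ large.

\subsection{The group}

Fix a $\bbZ$-basis $1,\alpha_1,\dots,\alpha_r$ of $\calo$ with $0<\alpha_i<1$. For $z\in\calo$, let $\|z\|$ be the sum of the absolute values of its coordinates. Note that $\|zz'\|=O(\|z\|\,\|z'\|)$. We identify $\calo/\bbZ$ with $\bbZ^r$, and give it its usual Cayley graph.

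As in \cite{DFG2}, it is convenient to work on several copies of the space. Our domain is
$$\cald=\{1,\dots,5\}\times(\bbR/\bbZ)^d,$$
a union of five \emph{sheets}, each identified with $[0,1)^d$. Rectangles are products of intervals closed on the left and open on the right, with endpoints in $\calo$. Let $\Rec(\cald)$ be the group of rectangle exchanges of $\cald$ with parameters in $\calo$. It embeds in $\Rec_d(\calo)$: choose $\lambda\in\calo\cap(0,\frac15]$, and rescale the sheets onto five disjoint cubes of side $\lambda$.

We use two kinds of elements.
\begin{enumerate}
\item For $a\in A$ and a finite union of rectangles $U$, the \emph{lamp} $a_U$ sends $(\sigma,x)$ to $(a\sigma,x)$ if $x\in U$, and is the identity elsewhere. If $U$ is the whole torus, we just write $a$.
\item For $v=(v_1,\dots,v_5)\in(\calo^d)^5$ with $\sum v_\sigma=0$, the \emph{rotation} $R_v$ sends $(\sigma,x)$ to $(\sigma,x+v_\sigma)$.
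\end{enumerate}
Let $e_1,\dots,e_d$ be the standard basis. A rotation is \emph{basic} if it translates one sheet by some $\alpha_ie_j$, another by $-\alpha_ie_j$, and fixes the other three. Every rotation is a product of $O(\|v\|)$ basic ones, where $\|v\|$ is the sum of the norms of the entries of $v$.

\begin{dfn}
Let $G<\Rec(\cald)$ be generated by the basic rotations, the elements $a\in A$, and the lamps $a_{\{x_j\in[0,\alpha_i)\}}$, for $a\in A$, $i\leq r$ and $j\leq d$.
\end{dfn}

For a given $j$, the group $A$ and the generators involving $x_j$ generate a group of interval exchanges of five circles. It embeds in $\Rec_1(\calo)$, so it is amenable if $r\leq2$ by \cite{JMMS}. These are the $d$ subgroups mentioned in the introduction.

\begin{lem}\label{lem_sweep}
Let $Y$ be a finite connected subset of $\calo/\bbZ$ containing $0$. Let $W\subset\bbR/\bbZ$ be a finite union of half-open arcs with endpoints in $Y$, and let $a\in A$ be an involution. Then $a_{\{x_j\in W\}}$ belongs to $G$, and has word length $O(\#Y)$.
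\end{lem}

\begin{proof}
The function $1_W$ has an even number of jumps. So its set of jumps is the boundary, modulo $2$, of a set of edges in a spanning tree of $Y$. To the edge joining $z$ to $z+\alpha_i$, associate the arc $z+[0,\alpha_i)$. Modulo $2$, the sum of the indicator functions of these arcs has the same jumps as $1_W$, so the two functions differ by a constant.

Let $R(z)$ be the rotation translating the four sheets moved by $a$ by $ze_j$, and the fifth sheet by $-4ze_j$. Then
$$a_{\{x_j\in z+[0,\alpha_i)\}}=R(z)\,a_{\{x_j\in[0,\alpha_i)\}}\,R(z)\m .$$
Multiply these commuting elements in the order given by a walk around the tree starting at $0$. Consecutive rotations combine into rotations whose lengths add up to $O(\#Y)$. Multiplying by $a$ if necessary, we get $a_{\{x_j\in W\}}$.
\end{proof}

By this lemma and \eqref{eq_comm}, $G$ contains all lamps. We now choose a generating set that behaves well under rescaling.

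\begin{dfn}
A \emph{swap} is an element $R_va_UR_v\m$, where $a$ is an involution, $U\subset[0,1)^d$ is a (possibly empty) rectangle, and $U+v_\sigma\subset[0,1)^d$ for every sheet $\sigma$ moved by $a$.
\end{dfn}

Here $U+v_\sigma$ is computed in $\bbR^d$, and not modulo $\bbZ^d$. The swap sends $(\sigma,x+v_\sigma)$ to $(a\sigma,x+v_{a\sigma})$ for $x\in U$, and is the identity elsewhere.

\begin{lem}
The group $G$ is generated by a finite set $S$ of swaps containing $1$.
\end{lem}

\begin{proof}
Swaps belong to $G$, so it suffices to write each generator of $G$ as a product of swaps. A lamp on a rectangle is a product of two swaps with $v=0$.

By symmetry, it remains to consider the basic rotation $R_w$ with $w=(\alpha e_j,-\alpha e_j,0,0,0)$ and $\alpha=\alpha_i$. Let $a=(12)(34)$ and $v=(\alpha e_j,0,0,0,-\alpha e_j)$. Then $R_w=(R_vaR_v\m)\,a$. Let $v'$ be obtained from $v$ by replacing $\alpha$ with $\alpha-1$, so that $R_{v'}=R_v$. Then
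$$R_vaR_v\m=\big(R_v\,a_{\{x_j\in[0,1-\alpha)\}}\,R_v\m\big)\big(R_{v'}\,a_{\{x_j\in[1-\alpha,1)\}}\,R_{v'}\m\big),$$
and both factors are swaps.
\end{proof}

We fix $S$, and for each $s\in S$ a triple $(a,U,v)$ describing it. Implied constants may depend on these choices and on $\calo$, $d$ and $p$, but not on the parameter $\rho$ below.

\subsection{A grid of small copies}

For an integer $\rho\geq1$, let
$$T=\{n_1\alpha_1+\dots+n_r\alpha_r\mid 0\leq n_i<\rho\}.$$
A \emph{row} is a subset of $T$ on which $n_2,\dots,n_r$ are fixed and $n_1$ takes all its values. There are $\rho^{r-1}$ rows.

\begin{lem}\label{lem_arith}
There is $u\in\calo\cap(0,1)$ with $\|u\|=O(\rho)$ such that the arcs $t+[0,u)$, for $t\in T$, are pairwise disjoint in $\bbR/\bbZ$.
\end{lem}

\begin{proof}
The distance in $\bbR/\bbZ$ between two distinct points of $T$ is $|z|$ for some non-zero $z\in\calo$ with $\|z\|=O(\rho)$. The $r$ other conjugates of $z$ are $O(\rho)$, and the field norm of $z$ is a non-zero integer. Hence $|z|\geq c\rho^{-r}$ for a constant $0<c<1$.

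Fix an integer $K$ with $K^{-r}\leq c$. By the pigeonhole principle, two of the points $\sum n_i\alpha_i$ with $0\leq n_i\leq K\rho$ are at distance at most $(K\rho)^{-r}$ in $\bbR/\bbZ$. Take this distance for $u$.
\end{proof}

For $\bt\in T^d$, the map $(\sigma,x)\mapsto(\sigma,\bt+ux)$, where $x\in[0,1)^d$, identifies $\cald$ with a small cell. For $g\in\Rec(\cald)$, let $\phi_\bt(g)$ be the conjugate of $g$ by this map, extended by the identity. Since $\calo$ is a ring, $\phi_\bt$ is an injective endomorphism of $\Rec(\cald)$. The $N=\rho^{rd}$ cells are disjoint, so the images of the $\phi_\bt$ commute.

If $s=R_va_UR_v\m$ is a swap and $J\subset T^d$, then
\begin{equation}\label{eq_parallel}
\prod_{\bt\in J}\phi_\bt(s)=R_{uv}\;a_{J+uU}\;R_{uv}\m .
\end{equation}
Indeed, both sides send $(\sigma,\bt+ux+uv_\sigma)$ to $(a\sigma,\bt+ux+uv_{a\sigma})$ for $\bt\in J$ and $x\in U$, and fix all other points. In particular, $\phi_\bt(G)\subset G$.

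\begin{prop}\label{prop_batch_rec}
The endomorphisms $\phi_\bt$ of $G$ satisfy \eqref{eq_batch} with $\Lambda=O(\rho^{(r+1)/2})$.
\end{prop}

\begin{proof}
Consider an action and a point $\xi$, and put $\varepsilon=\ell_\xi(S)$. Grouping the cells according to the generator chosen there, we write any product $\prod_\bt\phi_\bt(s_\bt)$ as a product of $\#S$ elements of the form \eqref{eq_parallel}. Since $\|uv\|=O(\rho)$, we have $\ell_\xi(R_{uv})=O(\rho\varepsilon)$. It remains to bound $\ell_\xi(a_{J+uU})$, for $U=U_1\times\dots\times U_d$ non-empty.

Let $I_j$ be the partition of $\bbR/\bbZ$ into the arcs $t+uU_j$, $t\in T$, and the complement of their union. Let $I=I_1\times\dots\times I_d$. The group $A^I$ maps to $G$ by sending each lamp to the corresponding lamp of $\cald$, and $a_{J+uU}$ is the image of a lamp. By Lemma \ref{lem_pattern}, it suffices to prove that
$$\ell_\xi(b_{\{x_j\in W\}})=O(\rho^{(r+1)/2}\varepsilon)$$
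for every $b\in A$ and every union $W$ of atoms of $I_j$. We may assume that $b$ is an involution. Multiplying by the constant lamp $b$ if necessary, we may also assume that $W$ is a union of arcs $t+uU_j$.

For fixed $b$ and $j$, these lamps form a finite abelian group. It is the direct product of $\rho^{r-1}$ subgroups $F_L$, one for each row $L$. Write $U_j=[z,z')$. For a lamp in $F_L$, the endpoints of $W$ lie in $(L+uz)\cup(L+uz')$. In the Cayley graph of $\calo/\bbZ$, this is the union of two segments with $\rho$ vertices, at distance $O(\rho)$ from $0$. So it is contained in a connected set that contains $0$ and has $O(\rho)$ vertices. By Lemma \ref{lem_sweep}, $\ell_\xi(F_L)=O(\rho\varepsilon)$. Lemma \ref{lem_sqrt} now bounds the displacement of the whole group by $O(\rho^{(r-1)/2}\cdot\rho\varepsilon)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_rec}]
By Proposition \ref{prop_batch_rec},
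$$\theta=4\Lambda(\#S/N)^{1/p}=O\big(\rho^{\frac{r+1}2-\frac{rd}p}\big).$$
The exponent is negative, so we can fix $\rho$ with $\theta<1$. Given an action, Proposition \ref{prop_crit} provides a point $\eta$ and a sequence $\bt_1,\bt_2,\dots$. Choose $g\neq1$ in $G$, and put $g_n=\phi_{\bt_1}\circ\dots\circ\phi_{\bt_n}(g)$. Then $\ell_\eta(g_n)\to0$. The $g_n$ are distinct, because the measure of the support of $g_n$ is $u^{dn}$ times that of $g$.
\end{proof}

\begin{rem}\label{rem_dim1}
In dimension one, the number of discontinuities of an interval exchange of a union of circles is comparable to $\ell_\xi(g)^2$ for an action on a Hilbert space (see \cite{Co}). A product of $N$ non-trivial elements supported in disjoint arcs has at least $N$ discontinuities. So $\Lambda$ is at least of order $\sqrt N$, and the argument gives no gain. In dimension $d$, the $N$ cells share their walls: they lie on $O(N^{1/d})$ hyperplanes.
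\end{rem}

\section{Brin--Thompson groups}

Let $\Can=\{0,1\}^{\bbN}$. A \emph{brick} is a set $q_1\Can\times\dots\times q_d\Can\subset\Can^d$, where the $q_j$ are finite words. The \emph{canonical map} between two bricks replaces the prefixes of the first by those of the second. The group $dV$ consists of the homeomorphisms of $\Can^d$ that are canonical on each brick of a finite partition. In this section, $d\geq2$ and $G=dV$.

\begin{thm}\label{thm_dV}
The group $G$ has property (T). For $1<p<\infty$, every affine isometric action of $G$ on an $L^p$-space has a fixed point.
\end{thm}

We will use that $V=1V$ is finitely generated \cite{CFP} and that $G$ is simple \cite{Br1,Br2}.

Any two non-empty clopen sets can be cut into the same number of bricks, so there is a piecewise canonical bijection between them. Applying this to complements gives the following \emph{extension property}. If $U$ is clopen, every piecewise canonical bijection between two proper non-empty clopen subsets of $U$ extends to an element of $G$ supported in $U$.

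\subsection{Acting in all cells at once}

Let $V_j<G$ be the copy of $V$ acting on the coordinate $x_j$. For $j\geq2$, the \emph{baker's map} $\beta_j\in G$ removes the first letter of $x_1$ and puts it in front of $x_j$. The next lemma is a variant of Brin's generation results, and we include a proof.

\begin{lem}\label{lem_gen}
The group $G$ is generated by $V_1,\dots,V_d$ and $\beta_2,\dots,\beta_d$. In particular, it is finitely generated.
\end{lem}

\begin{proof}
Let $G_0$ be the subgroup they generate. For disjoint bricks $P,P'$, let $(P\,P')$ be the transposition that exchanges them canonically. After subdividing, a conjugate of a transposition is a product of transpositions. Since $G$ is simple, transpositions generate $G$. So it suffices to show that $(P\,P')\in G_0$. Subdividing again, we may assume that all prefixes $q_j$ of $P$ and $q_j'$ of $P'$ have length at least $2$.

\emph{Case 1: $|q_j|=|q'_j|$ for all $j\geq2$.} The element $\prod_{j\geq2}\beta_j^{-|q_j|}$ moves all prefixes to the first coordinate. It conjugates $(P\,P')$ into $V_1$.

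\emph{Case 2: $q_j\Can\cap q'_j\Can=\emptyset$ for all $j\geq2$.} For each such $j$, some element of $V_j$ maps $q_j\Can$ and $q_j'\Can$ canonically onto $00\Can$ and $01\Can$. Conjugating by these elements brings us to Case 1.

In general, choose a brick $P''$ whose prefixes have the same lengths as those of $P'$, and such that $q''_j$ begins with a two-letter word that begins neither $q_j$ nor $q_j'$. Then $(P'P'')\in G_0$ by Case 1, and $(P\,P'')\in G_0$ by Case 2. Finally, $(P\,P')=(P'P'')(P\,P'')(P'P'')$.
\end{proof}

For a finite word $w$, consider the cell $Q_w=w\Can\times\Can^{d-1}$. Let $\phi_w(g)$ be the conjugate of $g$ by the canonical map $\Can^d\to Q_w$, extended by the identity. Thus $\phi_w$ is an isomorphism from $G$ onto the subgroup of elements supported in $Q_w$, and $\phi_w\circ\phi_{w'}=\phi_{ww'}$. We also consider the endomorphism $\Delta(g)=\phi_0(g)\phi_1(g)$, so that
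$$\Delta^k(g)=\prod_{|w|=k}\phi_w(g).$$
In words, $\Delta^k(g)$ acts as $g$ while skipping the first $k$ letters of $x_1$.

Embed $A$ in $V_2$ by letting it permute canonically five of the eight cylinders of length $3$, and fix an involution $a_0\in A$. Since $G$ is simple and finitely generated, it has a finite generating set $S$ consisting of $1$ and of conjugates of $a_0$. Word lengths refer to $S$.

The following lemma is where we need $d\geq2$: the second coordinate serves to store the letters being skipped.

\begin{lem}\label{lem_cheap}
There is a constant $C$ such that:
\begin{enumerate}
\item $|\Delta^k(g)|\leq C(k+1)^2|g|$ for all $g\in G$ and $k\geq0$;
\item $|\phi_w(a)|\leq C|w|$ for all $a\in A$ and all non-empty words $w$.
\end{enumerate}
\end{lem}

\begin{proof}
Since $\Delta^k$ is a homomorphism, it suffices to check the first assertion on a finite generating set, which we take from Lemma \ref{lem_gen}. If $g\in V_j$ with $j\geq2$, then $\Delta^k(g)=g$. If $g\in V_1$, then $\Delta^k(g)=\beta_2^{-k}g\beta_2^k$, which has length $O(k+1)$.

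The element $\Delta^k(\beta_j)$ moves the $(k+1)$-th letter of $x_1$ to the front of $x_j$. If $\pi\in V_1$ exchanges the first two letters of $x_1$, we therefore have
$$\Delta^k(\beta_j)=\beta_j\,\pi\,\Delta(\pi)\cdots\Delta^{k-1}(\pi).$$
By the previous case, this has length $O((k+1)^2)$.

For the second assertion, fix for $e\in\{0,1\}$ an element of $V_1$ mapping $Q_0$ canonically onto $Q_{0e}$. Consider also the element of $V_1$ that flips the first letter of $x_1$. A product $\gamma$ of at most $|w|$ of these three elements maps $Q_0$ canonically onto $Q_w$. Then $\phi_w(a)=\gamma\phi_0(a)\gamma\m$.
\end{proof}

We return to our fixed exponent $2\leq p<\infty$.

\begin{prop}\label{prop_batch_V}
There is $k\geq1$ such that the $N=2^k$ endomorphisms $\phi_w$ with $|w|=k$ satisfy the hypotheses of Proposition \ref{prop_crit}.
\end{prop}

\begin{proof}
Fix an integer $m>p$, and let $k=mn$ with $n\geq 1$. Implied constants do not depend on $n$. Consider an action and a point $\xi$, and put $\varepsilon=\ell_\xi(S)$.

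Cutting words into $m$ blocks of length $n$ identifies $I=\{0,1\}^k$ with a product of $m$ copies of $\{0,1\}^n$. The group $A^I$ embeds in $G$ by $a_J\mapsto\prod_{w\in J}\phi_w(a)$. A lamp that depends only on the $i$-th block has the form
$$\prod_{w\in J'}\Delta^{(i-1)n}\big(\phi_w(a)\big),\qquad J'\subset\{0,1\}^n.$$
By Lemma \ref{lem_cheap}, it has length $O(2^nn^3)$. By Lemma \ref{lem_pattern}, $\ell_\xi(a_J)=O(2^nn^3\varepsilon)$ for every $a\in A$ and every $J\subset I$.

Now let $s=\gamma a_0\gamma\m$ be a non-trivial element of $S$. For every $J\subset I$,
$$\prod_{w\in J}\phi_w(s)=\Delta^k(\gamma)\;(a_0)_J\;\Delta^k(\gamma)\m ,$$
as one checks in each cell. Since $|\Delta^k(\gamma)|=O(n^2)$, this element has displacement $O(2^nn^3\varepsilon)$. Any product $\prod_w\phi_w(s_w)$ is a product of at most $\#S$ such elements. So \eqref{eq_batch} holds with $\Lambda=O(2^nn^3)$, and
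$$\theta=O\big(n^3\,2^{n(1-m/p)}\big)$$
is less than $1$ for $n$ large.
\end{proof}

\subsection{Bounded orbits}

For a clopen set $U$, let $G_U$ be the group of elements supported in $U$.

\begin{prop}\label{prop_local}
Let $U\subset\Can^d$ be a proper non-empty clopen set. In every action of $G$, the subgroup $G_U$ has bounded orbits.
\end{prop}

\begin{proof}
By the extension property, all the subgroups $G_U$ are conjugate, so it suffices to treat one of them. By Propositions \ref{prop_batch_V} and \ref{prop_crit}, there are $\theta<1$, a point $\eta$, a constant $C$ and words $w_1,w_2,\dots$ of length $k$ such that
\begin{equation}\label{eq_decay}
\ell_\eta\big(\phi_{w_1\cdots w_n}(g)\big)\leq C\theta^n|g|\qquad\text{for all }g\in G\text{ and }n\geq0.
\end{equation}

For each pair of words $w,w'$ of length $k$, choose $t_{w,w'}\in G$ mapping $Q_w$ canonically onto $Q_{ww'}$. Let $L$ be the maximal length of these finitely many elements. For $n\geq1$, put
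$$\tau_n=\phi_{w_1\cdots w_{n-1}}(t_{w_n,w_{n+1}}).$$
This element maps $Q_{w_1\cdots w_n}$ canonically onto $Q_{w_1\cdots w_{n+1}}$, and \eqref{eq_decay} gives $\ell_\eta(\tau_n)\leq CL\theta^{n-1}$. So $\gamma_n=\tau_n\cdots\tau_1$ maps $Q_{w_1}$ canonically onto $Q_{w_1\cdots w_{n+1}}$, and
$$\ell_\eta(\gamma_n)\leq \frac{CL}{1-\theta}.$$

For every $g\in G$, we have $\phi_{w_1}(g)=\gamma_n\m\,\phi_{w_1\cdots w_{n+1}}(g)\,\gamma_n$. Therefore
$$\ell_\eta(\phi_{w_1}(g))\leq\frac{2CL}{1-\theta}+C\theta^{n+1}|g|.$$
Letting $n$ tend to infinity, we get a bound that does not depend on $g$. Thus $\phi_{w_1}(G)=G_{Q_{w_1}}$ has a bounded orbit, and hence all its orbits are bounded.
\end{proof}

\begin{lem}\label{lem_bg}
Let $\Can^d=U_1\sqcup U_2\sqcup U_3$ be a partition into non-empty clopen sets, and let $H_i$ be the pointwise stabilizer of $U_i$. Then $G=H_2H_1H_3\cup H_3H_1H_3$.
\end{lem}

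\begin{proof}
Let $g\in G$. Choose a brick $Z\subset U_1$ such that $gZ$ is contained in a single $U_i$. Both $U_1$ and $Z$ are proper subsets of $U_1\cup U_2$. By the extension property, there is $h\in H_3$ with $hU_1=Z$.

Choose $j\in\{2,3\}$ different from $i$. Then $ghU_1=gZ$ and $U_1$ are both proper subsets of the complement of $U_j$. So there is $h'\in H_j$ that agrees with $gh$ on $U_1$. Then $h'^{-1}gh\in H_1$, and $g\in H_jH_1H_3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_dV}]
Let $2\leq p<\infty$, and consider an action of $G$ on an $L^p$-space and a point $\xi$. Each $H_i$ in Lemma \ref{lem_bg} is of the form $G_U$, so $\ell_\xi(H_i)<\infty$ by Proposition \ref{prop_local}. Hence
$$\ell_\xi(G)\leq3\max_i\ell_\xi(H_i)<\infty,$$
and $G$ has a fixed point.

For $p=2$, this is property (T). For $1<p<2$, we use the theorem of Bader, Furman, Gelander and Monod \cite{BFGM} that every affine isometric action of a Kazhdan group on such an $L^p$-space has a fixed point.
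\end{proof}

\end{document}
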